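\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Ramanujan coverings and Ramanujan graphs\\ with a prescribed finite symmetry group}
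\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Galois coverings of $d$-regular graphs, for any fixed $d\geq3$. Interlacing families give Ramanujan coverings of bipartite graphs with cyclic group of order $2$, $3$ or $4$. We prove that almost every $d$-regular graph on $n$ vertices has, for every finite group $\Gamma$ of order at most $n^{1/6-\fa}$, a Galois covering with group $\Gamma$ whose new eigenvalues all have absolute value less than $2\sqrt{d-1}$. Here $\fa>0$ is arbitrary. The covering is random, conditioned so that certain cycles of logarithmic length do not lift to closed cycles of the same length. This moves the spectral edge inwards in all nontrivial representations at once, by more than the Tracy--Widom scale. As a consequence, every finite group $\Gamma$ is the full automorphism group of a non-bipartite $d$-regular Ramanujan graph on at most $|\Gamma|^{7+o(1)}$ vertices.
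\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}\label{s:intro}

This paper concerns the extreme eigenvalues of regular graphs on which a given finite group acts freely. A basic example is a shift $r$-lift of a graph, obtained by replacing each vertex by $r$ vertices and each edge by a cyclic shift between them. The group $\bZ/r\bZ$ acts on the result.

A connected $d$-regular graph is called Ramanujan if all its adjacency eigenvalues other than $\pm d$ have absolute value at most $2\sqrt{d-1}$. By the Alon--Boppana bound these are asymptotically the best spectral expanders; see the survey \cite{HLW}. Expanders with a prescribed symmetry group are used in the construction of quasi-cyclic and quantum error correcting codes \cite{PK,JMOPT}.

The first Ramanujan families \cite{LPS,Mar,Mor} are Cayley graphs of particular matrix groups, and they require $d-1$ to be a prime power. In arbitrary degree, bipartite Ramanujan graphs were obtained by Marcus, Spielman and Srivastava \cite{MSS}. Non-bipartite ones were obtained by Huang, McKenzie and Yau \cite{HMY}, who showed that a random regular graph is Ramanujan with probability bounded away from zero. A deterministic construction was recently announced in \cite{OAI}. These results in arbitrary degree do not allow one to choose the symmetry group.

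The natural way to impose a group $\Gamma$ is to take a Galois covering of a base graph. The covering is called Ramanujan if its new eigenvalues lie in $[-2\sqrt{d-1},2\sqrt{d-1}]$. The case $\Gamma=\bZ/2\bZ$ is the signing problem of Bilu and Linial \cite{BL}, solved for bipartite base graphs in \cite{MSS}. The interlacing method was extended to $\bZ/3\bZ$ in \cite{LPV,CV} and to $\bZ/4\bZ$ in \cite{CV}. Chandrasekaran and Velingker \cite{CV} asked for Ramanujan shift lifts of higher order. Hall, Puder and Sawin \cite{HPS} posed the question for general groups and representations, and obtained one-sided bounds for certain irreducible representations of complex reflection groups.

Some restrictions are unavoidable. A fixed graph has no Ramanujan shift lifts of very large order \cite{ACKM,HPS}, and some non-bipartite regular graphs have no Ramanujan $2$-covering \cite{Xu,Bei}. For large abelian groups, bounds of order $\sqrt d$ were proved in \cite{ACKM}, and bounds $2\sqrt{d-1}+\epsilon$ in \cite{JMOPT}. To our knowledge, the exact Ramanujan bound has not been reached for infinite families in every degree even when $\Gamma=\bZ/5\bZ$.

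The difficulty is that the new spectrum splits into blocks, one for each nontrivial irreducible representation of $\Gamma$, and all of them must be Ramanujan. For a uniformly random covering of a typical graph on $n$ vertices, the edge of each block is expected to fluctuate around $2\sqrt{d-1}$ on the Tracy--Widom scale $n^{-2/3}$. For $\Gamma=\bZ/2\bZ$ this is a theorem of Sodin \cite{Sod}. Each block should then fail with probability bounded below, which rules out a union bound.

Our first main result is that almost every $d$-regular graph has a Ramanujan covering with group $\Gamma$, for every $\Gamma$ of order up to $n^{1/6-\fa}$. The mechanism is the following. A typical base graph has $n^{1-o(1)}$ disjoint cycles of length about $\log_{d-1}n$. Each moves the edge of a block by about $n^{-3/2}$ times the normalized character of its monodromy. We choose these monodromies uniformly from $\Gamma\setminus\{1\}$. The mean normalized character is then $-1/(|\Gamma|-1)$ in \emph{every} nontrivial irreducible representation. All the edges move inwards by about $n^{-1/2}/|\Gamma|$, and this exceeds $n^{-2/3}$ when $|\Gamma|$ is smaller than $n^{1/6}$.

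Our second main result is a Ramanujan version of the theorems of Frucht \cite{Fru} and Sabidussi \cite{Sab}, who realized every finite group as the automorphism group of a $d$-regular graph. Because of the inward shift, the top of the spectrum of our covering comes entirely from the base graph. We use this to recover the fibres from the covering graph, and so to exclude all further automorphisms.

The proof absorbs the cycles into a self-consistent equation and controls the rest by the moment method. Corrections to a self-consistent equation were used in \cite{LS,HLY} to identify shifts of the edge larger than $n^{-2/3}$ for sparse random matrices. The effect of short cycles on the spectral radius of a regular graph was studied in \cite{AGV}. Our equation is a variant of Aomoto's equations for the Green's function of a tree \cite{Aom}, and we pass to a weighted non-backtracking operator as in \cite{Ana,BC}. The moment method for random labels on a sparse graph is used in \cite{Sod,MOP,JMOPT}. We need walks of length almost $n^{1/3}$, in which edges may have any multiplicity. To count them we bound the number of ways to traverse a subgraph by a permanent.

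\emph{Organization.} The model and the main results are stated in the remainder of Section \ref{s:intro}. Section \ref{s:edge} contains the estimate on the spectral edge, and Section \ref{s:aut} determines the automorphism group. Two estimates on small subgraphs of the base graph are proved in Appendices \ref{a:walks} and \ref{a:good}.

\emph{Conventions.} We fix $d\geq3$ and write $q=d-1$ and $\rho=2\sqrt q$. The constants $C,c>0$, and those implicit in $O(\cdot)$, depend only on $d$. The integer $n$ is large in terms of the fixed parameters, and $nd$ is even. ``With high probability'' means with probability tending to $1$ as $n\to\infty$. Graphs are simple unless called multigraphs. The cycle rank of a connected multigraph $K$ with $e(K)$ edges and $v(K)$ vertices is $e(K)-v(K)+1$. A directed edge $e$ has origin $o(e)$, terminus $t(e)$ and reversal $\bar e$. The symbol $\|\cdot\|$ denotes the Euclidean or the operator norm.

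\subsection{Random Galois coverings}

Let $H$ be a $d$-regular graph on $[n]=\{1,\dots,n\}$ with adjacency matrix $A_H$, and let $\Gamma$ be a finite group. A \emph{labelling} assigns to each directed edge $e$ an element $g_e\in\Gamma$, with $g_{\bar e}=g_e^{-1}$. The covering $H^g$ has vertex set $[n]\times\Gamma$, and $(o(e),h)$ is joined to $(t(e),hg_e)$. It is a $d$-regular graph on which $\Gamma$ acts freely by left multiplication. The orbits are the fibres $\{v\}\times\Gamma$.

Functions constant on fibres carry the spectrum of $H$, and the remaining eigenvalues are called \emph{new}. By the decomposition of the regular representation, the new eigenvalues are those of the Hermitian operators
\begin{equation}\label{e:Api}
(A_\pi\psi)(v)=\sum_{o(e)=v}\pi(g_e)\psi(t(e)),\qquad \psi:[n]\to\mathbb C^{\dim\pi},
\end{equation}
where $\pi$ runs over the nontrivial irreducible unitary representations of $\Gamma$.

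\begin{definition}[Conditioned labelling]\label{d:model}
Let $L$ be the largest even integer with $q^L\leq n/(\log n)^8$. Let $\cC$ be the set of cycles of length $L$ in $H$ that share no vertex with any other cycle of length $L$. For $|\Gamma|\geq2$, the conditioned labelling is uniformly distributed among the labellings whose product around each cycle of $\cC$ is different from $1$.
\end{definition}

Under this law, the labels of the individual edges outside the cycles of $\cC$ and the families of labels on the individual cycles are all independent. The former are uniform on $\Gamma$. The product around a cycle of $\cC$, from any starting point, is uniform on $\Gamma\setminus\{1\}$. The inward shift of the edge will be at least
\begin{equation}\label{e:eps}
\eps=\frac{1}{|\Gamma|\sqrt n\,(\log n)^5}.
\end{equation}

\subsection{Main Results}

We begin with the known facts about the base graph that we use.

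\begin{theorem}\label{t:known}
Let $H$ be a uniformly random $d$-regular graph on $[n]$, with eigenvalues $d=\lambda_1\geq\dots\geq\lambda_n$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item {\normalfont\cite[Theorem 1.2 and Corollary 1.3]{HMY}} For large $n$, we have $\max(\lambda_2,|\lambda_n|)\leq\rho$ with probability at least $3/5$.
\item {\normalfont\cite[Theorem 1.1]{HMY}} For each fixed $\mathfrak b>0$, with high probability $\lambda_i\geq\rho-C(i/n)^{2/3}-n^{-2/3+\mathfrak b}$ for all $i\leq n/2$.
\item {\normalfont\cite[Theorem 1.4]{HY}} With high probability, every unit eigenvector has $\|\psi\|_\infty^2\leq(\log n)^C/n$.
\item {\normalfont\cite{Bol,MW}} With high probability, $H$ has no nontrivial automorphism.
\end{enumerate}
\end{theorem}

Our first theorem bounds the new eigenvalues. Its proof does not use Theorem \ref{t:known}.

\begin{theorem}\label{t:cover}
Fix $d\geq3$, $0<\fa<1/6$ and $D>0$. With high probability, a uniformly random $d$-regular graph $H$ on $[n]$ has the following property. For every group $\Gamma$ with $2\leq|\Gamma|\leq n^{1/6-\fa}$, with probability at least $1-n^{-D}$ over the conditioned labelling $g$, every new eigenvalue $\lambda$ of $H^g$ satisfies
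\begin{equation}\label{e:main}
|\lambda|\leq2\sqrt{d-1}-\eps .
\end{equation}
\end{theorem}

In particular, shift lifts of polynomial order can preserve the Ramanujan property.

\begin{corollary}\label{c:shift}
Fix $d\geq3$ and $0<\fa<1/6$. All but a vanishing fraction of the non-bipartite $d$-regular Ramanujan graphs on $[n]$ have, for every $r\leq n^{1/6-\fa}$, a shift $r$-lift that is again a non-bipartite Ramanujan graph. Their bipartite double covers have shift $r$-lifts that are bipartite Ramanujan graphs.
\end{corollary}

The next theorem prescribes the whole automorphism group.

\begin{theorem}\label{t:frucht}
Fix $d\geq3$ and $\mathfrak d>0$. There is $n_0=n_0(d,\mathfrak d)$ such that the following holds for every finite group $\Gamma$ and every $n\geq\max(n_0,|\Gamma|^{6+\mathfrak d})$ with $nd$ even. There is a connected non-bipartite $d$-regular Ramanujan graph on $n|\Gamma|$ vertices whose automorphism group is isomorphic to $\Gamma$ and acts freely on the vertices.
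\end{theorem}

\begin{remark}
Theorem \ref{t:cover} concerns almost all base graphs, and not every Ramanujan base graph. It does not reach the lifts of superpolynomial order sought in \cite{CV} for algorithmic purposes. We do not claim that the exponent $1/6$ is optimal.
\end{remark}

\section{Edge Estimate for Random Coverings}\label{s:edge}

In this section we bound the norm of a single block $A_\pi$, for a deterministic base graph with four properties that we now describe. Fix $0<\fa<1/6$ and put
\begin{equation}\label{e:wR}
R=n^{1/3-\fa/3},\qquad w=q^{-L/2},\qquad\text{so that}\qquad 1\leq\frac{w\sqrt n}{(\log n)^4}\leq q .
\end{equation}

A connected multigraph with two roots $v_0,v_1$, possibly equal, is \emph{reduced} if all other vertices have degree at least $2$. Its \emph{nodes} are the roots and the vertices of degree at least $3$. Its edges split into \emph{chains}: paths, possibly closed, that join two nodes and have no node in their interior. If there are $N$ nodes and $t$ chains and the cycle rank is $s$, then $t-N=s-1$ and $2t\geq3N-4$. Hence
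\begin{equation}\label{e:chains}
N\leq2s+2,\qquad t\leq3s+1 .
\end{equation}

\begin{definition}\label{d:diagram}
A \emph{diagram} in $H$ consists of a connected subgraph $K$ with at most $R$ edges, two roots $v_0,v_1\in K$, and a set $\cM$ of vertex-disjoint cycles of length $L$ in $K$. We require that the rooted multigraph $K/\cM$, in which each cycle of $\cM$ is contracted to a vertex, be reduced. A cycle of $\cM$ is \emph{thin} if its image is not a node of $K/\cM$. If $K$ has cycle rank $s$, and $\cM$ has $p$ thin cycles and $p'$ others, the \emph{weight} of the diagram is
\begin{equation}\label{e:weight}
(\log n)^{40(s+1)}\,q^{-e(K)}\,q^{L(p/2+p')} .
\end{equation}
\end{definition}

\begin{proposition}\label{p:good}
There is a constant $C_0=C_0(d)$ such that a uniformly random $d$-regular graph $H$ on $[n]$ has the following properties with high probability.
\begin{enumerate}[label={\normalfont(P\arabic*)}]
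\item The eigenvalues $\lambda_2,\dots,\lambda_n$ have absolute value at most $(d+\rho)/2$.
\item The cycles of $\cC$ cover at least $q^L/4$ vertices.
\item Every subgraph with $v\leq\sqrt n$ vertices has at most $(1+C_0/\log n)v$ edges.
\item The total weight of all diagrams in $H$ is at most $n^3$.
\end{enumerate}
\end{proposition}

Proposition \ref{p:good} is proved in Appendix \ref{a:good}. The main estimate of this section is the following.

\begin{theorem}\label{t:edge}
Fix $D>0$. Let $H$ satisfy {\normalfont(P1)--(P4)}, let $2\leq|\Gamma|\leq n^{1/6-\fa}$, and let $\pi$ be a nontrivial irreducible unitary representation of $\Gamma$. For $n\geq n_0(d,\fa,D)$, the conditioned labelling satisfies
\begin{equation}
\bP\big(\|A_\pi\|\geq\rho-\eps\big)\leq n^{-D}.
\end{equation}
\end{theorem}

The proof occupies Sections \ref{s:sce}, \ref{s:moments} and \ref{s:proofedge}.

\subsection{Proof of Theorem \ref{t:cover} and Corollary \ref{c:shift}}

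\begin{proof}[Proof of Theorem \ref{t:cover}]
The properties in Proposition \ref{p:good} do not involve $\Gamma$. Apply Theorem \ref{t:edge} with $D+1$ in place of $D$, and take a union bound over the fewer than $n$ irreducible representations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:shift}]
By Theorem \ref{t:known}(i), the conclusion of Theorem \ref{t:cover} holds for all but a vanishing fraction of the non-bipartite Ramanujan graphs $H$. Take $\Gamma=\bZ/r\bZ$ and a labelling satisfying \eqref{e:main}. Apart from a simple eigenvalue $d$, the spectrum of $H^g$ lies in $[-\rho,\rho]$. Thus $H^g$ is connected, non-bipartite and Ramanujan. Its bipartite double cover is a shift $r$-lift of that of $H$, and its eigenvalues are those of $H^g$ together with their negatives.
\end{proof}

\subsection{Construction of the self-consistent equation}\label{s:sce}

For the rest of Section \ref{s:edge} we work under the assumptions of Theorem \ref{t:edge}, and $\bE$ refers to the labelling only. To treat both edges of the spectrum, fix a sign and put $U_e=\pm\pi(g_e)$ and $A=\pm A_\pi$. Since $L$ is even, the sign does not affect the product around a cycle of $\cC$. For such a product we have
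\begin{equation}\label{e:mean}
\bE[U_{e_1}\cdots U_{e_L}]=\frac1{|\Gamma|-1}\sum_{h\neq1}\pi(h)=-\frac{I}{|\Gamma|-1}.
\end{equation}
Fix an energy $E\in[\rho-\eps,d]$, and let
\begin{equation}\label{e:x}
x=\sqrt\eps,\qquad z_*=\frac{1-x/2}{\sqrt q},\qquad\text{so that}\qquad \frac{n^{-1/3+\fa/2}}{(\log n)^{5/2}}\leq x\leq n^{-1/4}.
\end{equation}

We partition the vertices into \emph{blocks}: the cycles of $\cC$, and the remaining single vertices. An edge is \emph{external} if it does not lie on a cycle of $\cC$. For a cycle $\beta\in\cC$, let $A_\beta$ be the part of $A$ coming from its $L$ edges. For a single vertex $\beta$, let $A_\beta=0$.

Given positive numbers $(\gamma_v)_{v\in[n]}$, define for every directed edge
\begin{equation}\label{e:zeta}
\zeta_e=\frac{2\gamma_{t(e)}}{1+\sqrt{1+4\gamma_{o(e)}\gamma_{t(e)}}},\qquad\text{so that}\qquad\zeta_e=\gamma_{t(e)}(1-\zeta_e\zeta_{\bar e}).
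\end{equation}
Let $\Sigma$ be the diagonal operator whose entry at $v$ is the sum of $\zeta_e$ over the external edges with $o(e)=v$. The Green's function of a block is $G_\beta=(E-A_\beta-\Sigma|_\beta)^{-1}$. Our self-consistent equation is
\begin{equation}\label{e:sce}
\bE[G_\beta(v,v)]=\gamma_vI\qquad\text{for every block $\beta$ and every $v\in\beta$.}
\end{equation}
A \emph{transition} in $\beta$ is a pair $(e,e')$ of external directed edges with $t(e),o(e')\in\beta$. It is a \emph{reflection} if $e'=\bar e$. Its amplitude is the matrix
\begin{equation}\label{e:sigma}
\sigma(e,e')=\zeta_e\left(\gamma_{t(e)}^{-1}G_\beta(t(e),o(e'))-\mathbf 1_{e'=\bar e}\,I\right).
\end{equation}
Equation \eqref{e:sce} says exactly that reflections have mean zero. The next proposition solves it, even for $E$ slightly below $\rho$, with amplitudes that decay faster than $q^{-1/2}$ per step.

\begin{proposition}\label{p:sce}
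There is a deterministic solution of \eqref{e:sce} with $c\leq\gamma_v\leq C$ and $\|G_\beta\|\leq C$, such that the following hold for all transitions.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item If $t(e)=o(e')$ and $e'\neq\bar e$, then $\|\sigma(e,e')\|\leq z_*$.
\item If $t(e)\neq o(e')$, and these vertices divide their cycle into arcs of lengths $j$ and $L-j$, then $\|\sigma(e,e')\|\leq z_*^{j+1}+z_*^{L-j+1}$.
\item A reflection in a single vertex has amplitude $0$. A reflection in a cycle has $\bE[\sigma(e,\bar e)]=0$ and $\|\sigma(e,\bar e)\|\leq C_*z_*^{L+1}$, where $C_*\geq1$ depends only on $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Brouwer's theorem on the compact convex set of triples $(z,\delta,Y)$ satisfying
\begin{equation}\label{e:domain}
\frac1{2q}\leq z\leq\frac{1-x}{\sqrt q},\qquad \sum_v\delta_v=0,\quad\|\delta\|_\infty\leq\theta:=w(\log n)^2,\qquad\|Y\|_\infty\leq w^2(\log n)^5 .
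\end{equation}
Here $\delta,Y\in\mathbb R^n$, and $Y$ vanishes off the cycles of $\cC$. To such a triple we associate
\begin{equation}
\gamma_0=\frac z{1-z^2},\qquad\gamma_v=\gamma_0(1+\delta_v),\qquad V_0=-\frac{2z^L(1-z^2)}{(|\Gamma|-1)\gamma_0(1+z^2)},
\end{equation}
and the potential $V$ equal to $V_0+Y_v$ on the cycles and to $0$ elsewhere. Then $\|V\|_\infty=O(w)$ and $\zeta_e=z(1+O(\theta))$. Since $\theta=o(x)$, the number $z_1=\max_e\zeta_e$ satisfies
\begin{equation}\label{e:z1}
z_1\leq(1-3x/4)q^{-1/2}.
\end{equation}

\emph{The vertex equations.} Define
\begin{equation}
\Phi_v=\frac1{\gamma_v}+\sum_{o(e)=v}\zeta_e+V_v-E,
\end{equation}
where the sum is over all edges leaving $v$. Differentiating \eqref{e:zeta} gives
\[
\zeta_e=z+\frac{z(\delta_{t(e)}-z^2\delta_{o(e)})}{1+z^2}+O(\theta^2).
\]
Therefore
\begin{equation}\label{e:Phi}
\Phi_v=qz+\frac1z-E-(S\delta)_v+V_v+O(\theta^2),\qquad S=\frac z{1+z^2}\left(z^{-2}+qz^2-A_H\right).
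\end{equation}
We have $z^{-2}+qz^2\geq d$ for $z\leq q^{-1/2}$. By (P1), a vector $f$ of mean zero satisfies $\|(A_H/d)^jf\|_\infty\leq\min(1,\sqrt n\,e^{-cj})\|f\|_\infty$. The Neumann series thus gives
\begin{equation}\label{e:stab}
\|S^{-1}f\|_\infty\leq C\log n\,\|f\|_\infty\qquad\text{for all $f$ of mean zero.}
\end{equation}

\emph{The cycle equations.} Fix $\beta\in\cC$. Let $M$ be $-A_\beta$ plus the diagonal operator with entries $1/\gamma_v+\zeta_{e}+\zeta_{e'}$, where $e,e'$ are the two edges of the cycle leaving $v$. Its inverse is
\begin{equation}\label{e:G0}
G^0(v,u)=\gamma_v\sum_{(e_1,\dots,e_j)}\zeta_{e_1}\cdots\zeta_{e_j}U_{e_1}\cdots U_{e_j},
\end{equation}
where the sum is over the non-backtracking walks from $v$ to $u$ along the cycle, including the empty walk if $u=v$. Indeed, the series converges by \eqref{e:z1}. In the product $G^0M$ the empty walk contributes $I$. A walk with last edge $e$ contributes a multiple of $1/\gamma_{t(e)}+\zeta_{\bar e}-1/\zeta_e$, which vanishes by \eqref{e:zeta}.

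In particular $\|G^0(v,u)\|\leq Cz_1^{\dist(v,u)}$, with distance measured along the cycle, and $\|G^0\|\leq C$. Put $G=(M+V|_\beta)^{-1}$. Expanding in $V$, and using the triangle inequality for the distance, we obtain
\begin{equation}\label{e:GG0}
\|G-G^0\|\leq Cw,\qquad\|G(v,u)-G^0(v,u)\|\leq CLw\,z_1^{\dist(v,u)} .
\end{equation}
The law of the labels is invariant under simultaneous conjugation. By Schur's lemma, $\bE[G(v,v)]=(\gamma_v+\Psi_v)I$ for a real number $\Psi_v$.

We compute $\Psi_v$ from $G=G^0-G^0VG^0+O(w^2)$. In $G^0(v,v)$, the two walks that go once around the cycle are evaluated by \eqref{e:mean}, and longer walks contribute $O(w^2)$. Thus
\[
\bE[G^0(v,v)]=\Big(\gamma_v-\frac{2\gamma_0z^L}{|\Gamma|-1}\Big)I+O(L\theta w).
\]
Next let $u$ be $j$ steps ahead of $v$ on the cycle, with $0\leq j<L$. Then $G^0(v,u)=\gamma_0(z^jU+z^{L-j}U')+O(L\theta)$ for unitary matrices $U,U'$. Hence
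\[
G^0(v,u)G^0(u,v)=\gamma_0^2\,T(v,u)I+O(L\theta),\qquad T(v,u)=\sum_{i\in\bZ}z^{2|j+iL|}.
\]
The circulant matrix $T$ has row sums $(1+z^2)/(1-z^2)$. Its inverse has diagonal entries $(1+z^4)/(1-z^4)$, entries $-z^2/(1-z^4)$ between neighbours, and no others. So $T^{-1}$ is bounded on $\ell^\infty$. By the choice of $V_0$,
\begin{equation}\label{e:Psi}
\Psi_v=-\frac{2\gamma_0z^L}{|\Gamma|-1}-\gamma_0^2(TV)_v+O(L^2\theta w)=-\gamma_0^2(TY)_v+O\big(w^2(\log n)^4\big).
\end{equation}

\emph{The fixed point.} Write $\Phi=\langle\Phi\rangle+\Phi^\perp$, where $\langle\Phi\rangle$ is the average of $\Phi$. Define
\[
\delta'=\delta+S^{-1}\Phi^\perp,\qquad Y'=Y+\gamma_0^{-2}T^{-1}\Psi\quad\text{on each cycle},
\]
and let $z'$ be the point of the interval in \eqref{e:domain} nearest to $z+\langle\Phi\rangle$. By \eqref{e:Phi}, \eqref{e:stab} and \eqref{e:Psi}, we have $\|\delta'\|_\infty=O(w\log n)$ and $\|Y'\|_\infty=O(w^2(\log n)^4)$. This is therefore a continuous map of the set \eqref{e:domain} into itself, and it has a fixed point. There $\Phi^\perp=0$ and $\Psi=0$.

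Let $\varphi$ be the fraction of vertices on the cycles of $\cC$. By (P2), $\varphi\geq1/(4nw^2)$. Averaging \eqref{e:Phi} gives
\begin{equation}\label{e:avg}
\langle\Phi\rangle=qz+\frac1z-E+\varphi V_0+O\big(w^2(\log n)^5\big),
\end{equation}
and the error is $o(\eps)$. At $z=1/(2q)$ we have $qz+1/z\geq d+1$, so $\langle\Phi\rangle>0$. At $z=(1-x)/\sqrt q$ we have $qz+1/z\leq\rho+C\eps$ and $z^L\geq w/2$. In that case
\[
-\varphi V_0\geq\frac{c}{nw|\Gamma|}\geq c\,\eps\log n ,
\]
and $E\geq\rho-\eps$ gives $\langle\Phi\rangle<0$. Neither endpoint can be a fixed point. So $z$ is interior, and $z'=z$ forces $\langle\Phi\rangle=0$.

\emph{Conclusion.} Since $\Phi=0$, we have $G_\beta=\gamma_vI$ for a single vertex $\beta=\{v\}$, and $G_\beta=G$ for a cycle. Together with $\Psi=0$ this proves \eqref{e:sce}. On a cycle, \eqref{e:G0} and \eqref{e:GG0} give $\|G(v,v)-\gamma_vI\|\leq Cw$. For $u\neq v$ they give
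\[
\|G(v,u)\|\leq\gamma_v(1+CLw)(z_1^j+z_1^{L-j}).
\]
Finally, $(1+CLw)z_1\leq z_*$ by \eqref{e:z1}, and $z_*^{L+1}\geq cw$ because $xL\to0$. These bounds imply (a), (b) and (c).
\end{proof}

Let $B$ be the operator on $\mathbb C^{\dim\pi}$-valued functions of external directed edges with entries
\begin{equation}
B(e,e')=\sigma(e,e')U_{e'}
\end{equation}
for transitions $(e,e')$, and zero otherwise. Decay of its powers keeps $E$ away from the spectrum of $A$.

\begin{lemma}\label{l:ihara}
If $\|B^k\|\leq1/2$ for some $k\geq1$, then every $\psi$ satisfies
\[
\|\psi\|\leq C\,\|(E-A)\psi\|\sum_{m=0}^{k-1}\|B^m\| .
\]
\end{lemma}

\begin{proof}
Let $\phi=(E-A)\psi$, and for external $e$ put $f(e)=\psi(t(e))-\zeta_eU_{\bar e}\psi(o(e))$. Then $U_ef(e)=U_e\psi(t(e))-\zeta_e\psi(o(e))$. Summing over the external edges leaving each vertex of a block $\beta$ gives
\begin{equation}\label{e:psi}
\psi(v)=\sum_{u\in\beta}G_\beta(v,u)\Big(\phi(u)+\sum_{\substack{e'\text{ external}\\o(e')=u}}U_{e'}f(e')\Big),\qquad v\in\beta .
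\end{equation}
The definitions of $f(e)$ and $f(\bar e)$ also give $f(e)=(1-\zeta_e\zeta_{\bar e})\psi(t(e))-\zeta_eU_{\bar e}f(\bar e)$. Substitute \eqref{e:psi} and use \eqref{e:zeta}. We find $f=Bf+f_0$ with $\|f_0\|\leq C\|\phi\|$. Iterating, $f=B^kf+\sum_{m<k}B^mf_0$, and so $\|f\|\leq C\|\phi\|\sum_{m<k}\|B^m\|$. The claim follows from \eqref{e:psi}.
\end{proof}

\subsection{Moments of the non-backtracking operator}\label{s:moments}

We now estimate the Hilbert--Schmidt norm of the powers of $B$.

\begin{proposition}\label{p:moment}
Let $k=\lceil(\log n)^2/x\rceil$. For $0\leq m\leq k$ we have
\begin{equation}
\bE\big[\|B^m\|_{\rm HS}^2\big]\leq n^7e^{-xm}.
\end{equation}
\end{proposition}

We prepare the proof with two lemmas on walks in a small subgraph $K$. Put
\begin{equation}\label{e:y}
y=C_*^{1/L}q^{-1/2}\leq e^{C/\log n}q^{-1/2}.
\end{equation}
For directed edges $e,e'$ of $K$, let $Q_K(e,e')$ be the sum of $y^j$ over all non-backtracking walks $(e,e_1,\dots,e_j,e')$ in $K$, with $j\geq0$.

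\begin{lemma}\label{l:Q}
If $K\subset H$ has at most $\sqrt n$ vertices, then $\|Q_K\|\leq(\log n)^5$.
\end{lemma}

Lemma \ref{l:Q} is proved in Appendix \ref{a:walks}. It allows us to sum over all ways of traversing $K$ at a polylogarithmic cost per independent cycle.

\begin{lemma}\label{l:traverse}
Let $K\subset H$ be reduced, with roots $v_0,v_1$, cycle rank $s$ and at most $R$ edges. Consider pairs $(W,W')$ of nonempty non-backtracking walks in $K$ from $v_0$ to $v_1$. Call a step \emph{free} if it is the first or second traversal of its undirected edge, reading $W$ and then $W'$. Let $b(W,W')$ be the number of steps that are not free. Then
\begin{equation}
\sum_{(W,W')}y^{b(W,W')}\leq n^3(\log n)^{35(s+1)}.
\end{equation}
\end{lemma}

\begin{proof}
Both walks are concatenations of complete chains. Call the first and second traversals of a chain \emph{passages}. The free steps are exactly the steps of the passages. We first fix the number of passages of each chain, and the direction of each passage. By \eqref{e:chains} there are at most $C^{s+1}$ choices, and the total number $J$ of passages is at most $6s+2$.

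Next we fix which passages come first and last in $W$, and in $W'$ if it has any. There are at most $(J+1)^4$ choices. The walk $W$ begins with a passage. So at most three pieces do not lie between two passages of the same walk: the end of $W$, and the beginning and end of $W'$ (or the whole of $W'$). By Lemma \ref{l:Q}, the sum of $y^{\rm length}$ over all non-backtracking walks in $K$ is at most $1+2R+2R\|Q_K\|\leq n$. These pieces contribute at most $n^3$.

It remains to choose the successor of each passage that is not last, and the connecting walks. The successor map is a bijection from the passages that are not last to those that are not first. For passages $a,a'$, let $\widetilde Q(a,a')$ be the entry of $Q_K$ indexed by the last edge of $a$ and the first edge of $a'$. The remaining sum is at most the permanent of a square submatrix of $\widetilde Q$. A directed edge is the last edge of at most two passages, and the first edge of at most two. Hence $\|\widetilde Q\|\leq2\|Q_K\|$.

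A $j\times j$ matrix $X$ satisfies $|\operatorname{per}X|\leq\|X\|^j$ \cite{MN}. Indeed, $\operatorname{per}X=\langle\Omega,X^{\otimes j}\Omega\rangle$, where $\Omega$ is the normalized symmetrization of the tensor product of the $j$ standard basis vectors. The total is therefore at most $C^{s+1}(J+1)^4n^3(2(\log n)^5)^J$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:moment}]
The case $m=0$ is clear. For $m\geq1$, the quantity $\|B^m\|_{\rm HS}^2$ is the sum of
\begin{equation}\label{e:term}
\Tr\Big[B(e_0,e_1)\cdots B(e_{m-1},e_m)\big(B(e_0',e_1')\cdots B(e_{m-1}',e_m')\big)^*\Big]
\end{equation}
over sequences of external edges with $e_0=e_0'$ and $e_m=e_m'$. The amplitudes depend only on the labels on the cycles, and $\bE[U_e]=0$ for external $e$. By independence and Proposition \ref{p:sce}(c), the expectation of \eqref{e:term} vanishes unless all of the following hold.
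\begin{enumerate}[label=(\roman*)]
\item Every undirected edge in the list $e_0,\dots,e_m,e_0',\dots,e_m'$ occurs at least twice.
\item If a cycle of $\cC$ hosts exactly one of the $2m$ transitions, then this transition is not a reflection.
\item There is no reflection in a single vertex.
\end{enumerate}
We bound the remaining terms by $\dim\pi$ times the product of the norms of the amplitudes.

\emph{Expansion into walks.} We fill in each transition by a path, following the cases of Proposition \ref{p:sce}. In case (a) we insert nothing. In case (b) we insert one of the two arcs, according to the two terms of the bound. In case (c) we insert one full turn around the cycle, in a fixed direction.

This gives two non-backtracking walks $W,W'$ in $H$ from $v_0=o(e_0)$ to $v_1=t(e_m)$. They determine the two sequences and the choices of arcs. If $r$ is the number of reflections, the pair contributes at most
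\begin{equation}\label{e:contrib}
(\dim\pi)\,C_*^rz_*^{|W|+|W'|-2}\leq q(\dim\pi)\,e^{-xm}\cdot C_*^rq^{-(|W|+|W'|)/2}.
\end{equation}

\emph{The associated diagram.} Let $\cM$ be the set of cycles of $\cC$ containing an edge that is traversed exactly once by $W$ and $W'$ together. Let $K$ be the union of the two walks and the cycles of $\cM$. It is connected. By \eqref{e:x}, it has at most $(2k+2)(L+1)\leq R$ edges. A vertex of $K$ other than the roots has degree at least $2$, because the walks do not backtrack.

Consider $\beta\in\cM$ containing neither root. Its degree in $K/\cM$ is the number of its \emph{ports}, that is, of external directed edges of $K$ starting in $\beta$. If there were only one port, all transitions in $\beta$ would be reflections. By (ii) there would be at least two of them. Every edge of $\beta$ would then be traversed at least twice, which contradicts $\beta\in\cM$. Hence $K/\cM$ is reduced, and $(K,v_0,v_1,\cM)$ is a diagram.

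We claim that every edge of a thin cycle $\beta$ is traversed. This is clear if $\beta$ hosts a reflection. Otherwise every transition in $\beta$ uses each of the two ports once, and by (i) there are at least two transitions. Since some edge of $\beta$ is traversed exactly once, the ports start at distinct vertices and one of the two arcs between them is used exactly once. The other arc is then used as well.

\emph{Summation.} By (i) and the definition of $\cM$, every edge of $K$ outside the cycles of $\cM$ is traversed at least twice. With $p,p'$ as in Definition \ref{d:diagram}, the number of free steps is therefore at least $2e(K)-Lp-2Lp'$.

A reflection consists of $L$ steps on a cycle of $\cC$ contained in $K$. We may thus distribute the factor $C_*^r$ by giving a factor $C_*^{1/L}$ to every step on such a cycle. There are at most $s$ such cycles, where $s$ is the cycle rank of $K$, and each carries at most $2L$ free steps. Recalling \eqref{e:y}, we get
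\[
C_*^rq^{-(|W|+|W'|)/2}\leq C_*^{2s}\,q^{-e(K)}q^{L(p/2+p')}\,y^{b(W,W')}.
\]
By Lemma \ref{l:traverse}, the sum of the right side over all pairs with a given diagram is at most $n^3$ times the weight \eqref{e:weight}. Now \eqref{e:contrib} and (P4) give
\[
\bE\big[\|B^m\|_{\rm HS}^2\big]\leq q(\dim\pi)\,n^6e^{-xm}\leq n^7e^{-xm}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:edge}}\label{s:proofedge}

\begin{proof}[Proof of Theorem \ref{t:edge}]
Let $\eta=n^{-D-10}$, and fix a sign and an energy $E\in[\rho-\eps,d]$. Suppose that $A$ has an eigenvalue within distance $\eta$ of $E$. By Lemma \ref{l:ihara}, either $\|B^k\|>1/2$ or $\sum_{m<k}\|B^m\|\geq c/\eta$. By Proposition \ref{p:moment} and Markov's inequality for second moments, this has probability at most
\[
4n^7e^{-(\log n)^2}+C\eta^2k^2n^7\leq C\eta^2n^8 .
\]
Take a union bound over the two signs and over an $\eta$-net of $[\rho-\eps,d]$ with at most $C/\eta$ points. Since $\|A_\pi\|\leq d$, we conclude that $\bP(\|A_\pi\|\geq\rho-\eps)\leq C\eta n^8\leq n^{-D}$.
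\end{proof}

\section{Automorphisms: Proof of Theorem \ref{t:frucht}}\label{s:aut}

A partition of the vertices of a graph into cells is \emph{equitable} if the number of neighbours of a vertex in any given cell depends only on the cell of that vertex. The orbits of a group of automorphisms form such a partition. We need the following fact. For large $d$, a stronger statement is proved in \cite{IMMPTZ}.

\begin{proposition}\label{p:equitable}
Fix $d\geq3$ and $\fa>0$. With high probability, the only equitable partition of a uniformly random $d$-regular graph on $[n]$ with at least $n^\fa$ cells is the partition into single vertices.
\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{t:frucht}]
Put $\fa=1/6-1/(6+\mathfrak d)$, so that $|\Gamma|\leq n^{1/6-\fa}$. For large $n$ we can choose $H$ satisfying all four conclusions of Theorem \ref{t:known}, with $\mathfrak b=\fa/2$, and those of Theorem \ref{t:cover} and Proposition \ref{p:equitable}. If $\Gamma$ is trivial, take $H$ itself. Otherwise choose $g$ satisfying \eqref{e:main}. Apart from a simple eigenvalue $d$, the spectrum of $H^g$ lies in $[-\rho,\rho]$. So $H^g$ is connected, non-bipartite and Ramanujan.

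Let $\mathcal E$ be the sum of the eigenspaces of $H^g$ with eigenvalue greater than $\rho-\eps$. By \eqref{e:main}, every function in $\mathcal E$ is constant on fibres. Since $\eps\geq n^{-2/3+\fa}(\log n)^{-5}$, Theorem \ref{t:known}(ii) gives $\dim\mathcal E\geq n^\fa$.

The group $\Aut(H^g)$ preserves $\mathcal E$. The kernel $\mathcal N$ of this action is a normal subgroup containing $\Gamma$. Its orbits are unions of fibres, so they project to an equitable partition of $H$. The functions in $\mathcal E$ are constant on these orbits, so there are at least $n^\fa$ cells. By Proposition \ref{p:equitable}, the orbits of $\mathcal N$ are exactly the fibres.

Since $\mathcal N$ is normal, every automorphism of $H^g$ permutes the fibres. It induces an automorphism of $H$, which is trivial by Theorem \ref{t:known}(iv). After composing with an element of $\Gamma$, we may assume that it preserves every fibre and fixes a vertex. The neighbours of a vertex lie in distinct fibres, and $H^g$ is connected. It therefore fixes every vertex. Hence $\Aut(H^g)=\Gamma$.
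\end{proof}

\begin{proof}[Proof of Proposition \ref{p:equitable}]
We may assume (P1) and Theorem \ref{t:known}(iii). By Lemma \ref{l:sparse} below, we may also assume that every set of $v\leq cn$ vertices spans fewer than $6v/5$ edges. Consider an equitable partition with cells of sizes $n_1,\dots,n_m$, where $n^\fa\leq m<n$.

\emph{All cells are small.} The functions constant on cells form an invariant subspace of $A_H$, with an orthonormal basis of eigenvectors $\psi_1,\dots,\psi_m$. For $v$ in the $i$-th cell,
\[
\frac1{n_i}=\sum_{j=1}^m\psi_j(v)^2\leq\frac{m(\log n)^C}n .
\]
At least half of the cells have size at most $2n/m$. Their union $\mathcal S$ therefore has at least $n/(2(\log n)^C)$ vertices.

Let $\mathcal T$ be any cell, of size $n^{1-\alpha}$. If $j<\dist(\mathcal S,\mathcal T)$, then (P1) gives
\[
0=\langle\mathbf 1_{\mathcal S},(A_H/d)^j\mathbf 1_{\mathcal T}\rangle\geq\frac{|\mathcal S||\mathcal T|}n-e^{-cj}\sqrt{|\mathcal S||\mathcal T|}.
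\]
Thus $\dist(\mathcal S,\mathcal T)\leq C(\alpha\log n+\log\log n)$. Counting the edges between two adjacent cells shows that their sizes differ by a factor of at most $d$. Hence $n^{1-\alpha}\leq2n^{1-\fa+C\alpha}(\log n)^C$, and so
\begin{equation}\label{e:small}
n_i\leq n^{1-c\fa}\qquad\text{for all }i .
\end{equation}

\emph{Many vertices are not alone in their cell.} Let $\mathcal U\neq\emptyset$ be the union of the cells of size at least $2$. Let $\mathcal U'$ be the set of its neighbours outside $\mathcal U$, and let $b\leq d|\mathcal U|$ be the number of edges between the two sets. A vertex of $\mathcal U'$ forms a cell by itself, so it is adjacent to a whole cell of $\mathcal U$. Thus $|\mathcal U'|\leq b/2$. The ratio of edges to vertices in $\mathcal U\cup\mathcal U'$ is at least
\[
\frac{d|\mathcal U|+b}{2|\mathcal U|+b}\geq\frac{2d}{d+2}\geq\frac65 .
\]
It follows that $|\mathcal U|\geq cn$, and therefore
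\begin{equation}\label{e:many}
n-m\geq|\mathcal U|/2\geq cn .
\end{equation}

\emph{First moment.} We count the equitable partitions satisfying \eqref{e:small} and \eqref{e:many} in the configuration model, recalled in Appendix \ref{a:good}. There are at most $2^n$ sequences $(n_1,\dots,n_m)$, and each gives at most $\prod_i(n/n_i)^{n_i}$ ordered partitions. Every partition is counted $m!$ times in this way.

The graph on $[m]$ that records which cells are adjacent has maximum degree at most $d$. There are at most $C^mm^{dm/2}$ such graphs. Given this graph, there are at most $(d+1)^{dn}$ ways to specify, for each half-edge, the cell of its partner.

The number $e_{ij}$ of edges between cells $i$ and $j$ is at most $d\sqrt{n_in_j}$. So the number of pairings consistent with these choices is at most
\[
\prod_{i<j}e_{ij}!\prod_i(2e_{ii}-1)!!\leq\prod_i(dn_i)^{dn_i/2}.
\]
Each has probability at most $C^n(dn)^{-dn/2}$. The expected number of partitions is therefore at most $C^n$ times the maximum of
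\[
\Big(m^m\prod_i(n_i/n)^{n_i}\Big)^{d/2-1}\leq\Big(\prod_i(n_i/n)^{n_i-1}\Big)^{d/2-1}\leq n^{-c\fa n}.
\]
The first inequality is $\prod_i(n_i/n)\leq m^{-m}$, and the second follows from \eqref{e:small} and \eqref{e:many}. The expectation tends to zero.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l:Q}}\label{a:walks}

We remove a well separated set of edges from $K$, so that each remaining component has at most one cycle. The removed edges are then treated as a perturbation. Recall that the $2$-core of a graph is its largest subgraph of minimum degree at least $2$.

\begin{proof}[Proof of Lemma \ref{l:Q}]
Let $h=\lfloor\log n/(7C_0)\rfloor$. Suppose that a component of the $2$-core of a subgraph of $K$ is not a cycle, and has $v$ vertices and $e$ edges. Its vertices of degree at least $3$ divide it into at most $3(e-v)$ chains. By (P3) this number is at most $3C_0v/\log n$. One of the chains therefore has length at least $2h+1$.

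Starting from $K$, repeatedly choose such a chain and delete an edge with at least $h$ edges of the chain on each side. When this is no longer possible, we are left with a graph $F$ in which every component has at most one cycle. Let $X$ be the set of deleted edges, taken with both orientations.

\emph{Separation.} We claim that a non-backtracking walk with first and last edge in $X$, and all inner edges in $F$, has at least $h$ inner edges. Reversing the walk if necessary, assume that its first edge was deleted no later than its last. Just before this deletion the whole walk is present, and both end edges are in the $2$-core. A non-backtracking walk cannot return from a pendant tree, so the whole walk is in the $2$-core. It must follow the chosen chain. The next $h$ edges of this chain leave the $2$-core with the deletion, so they never enter $X$. This proves the claim.

\emph{Walks in $F$.} Orient the edges of $F$ so that every vertex has at most one outgoing edge, leading to its \emph{parent}. Let $P(u,v)=1$ if $v$ is the parent of $u$, and $P(u,v)=0$ otherwise. Each row of $P^i$ has at most one nonzero entry, so $\|P^i\|^2$ is the largest column sum. It is at most $\min(2q^i,\sqrt n)$. Splitting the sum at $i=\log_qn$ and using \eqref{e:y}, we get
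\begin{equation}\label{e:P}
\sum_{i\geq0}y^i\|P^i\|\leq C\log n .
\end{equation}
A non-backtracking walk in $F$ consists of some steps towards parents, followed by some steps towards children. Let $Q_F'$ be defined like $Q_K$, on all directed edges of $K$, but with the inner edges restricted to $F$. Put $I_t(e,v)=\mathbf 1_{t(e)=v}$ and $I_o(e,v)=\mathbf 1_{o(e)=v}$. Then, entrywise,
\begin{equation}\label{e:QF}
Q_F'\leq\sum_{i,j\geq0}y^{i+j}(I_tP^i)(I_oP^j)^T,\qquad\text{and so}\qquad\|Q_F'\|\leq C(\log n)^2 .
\end{equation}

\emph{Walks between deleted edges.} Let $\Xi$ be the restriction of $Q_F'$ to $X\times X$. By separation, only the terms with $i+j\geq h$ in \eqref{e:QF} are needed to bound it. Put $r=\lfloor(h-1)/2\rfloor$.

Suppose that two distinct $e,e'\in X$ had termini with the same $r$-th ancestor. Ascend from both until the first coincidence. This would give a non-backtracking walk from $e$ to $\bar e'$ with at most $2r<h$ inner edges, all in $F$, which is impossible. Hence $\|\mathbf 1_XI_tP^r\|\leq1$, and by reversal $\|\mathbf 1_XI_oP^r\|\leq1$. Every term with $i+j\geq h$ has $i\geq r$ or $j\geq r$. So \eqref{e:P} gives
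\[
\|\Xi\|\leq Cy^r(\log n)^2\leq1/2 .
\]
Finally, cut a walk in $K$ at its inner edges that belong to $X$. Since $y\leq1$, we have entrywise
\[
Q_K\leq Q_F'+Q_F'\mathbf 1_X\Big(\sum_{j\geq0}\Xi^j\Big)\mathbf 1_XQ_F' .
\]
Thus $\|Q_K\|\leq C(\log n)^4$.
\end{proof}

\section{Proof of Proposition \ref{p:good}}\label{a:good}

In the configuration model each vertex has $d$ half-edges, and the $dn$ half-edges are paired uniformly at random. The resulting multigraph is simple with probability bounded away from zero, and conditionally on this it is uniform \cite{Bol2}. It is therefore enough to prove statements of high probability in this model.

\begin{lemma}\label{l:sparse}
With high probability, {\normalfont(P3)} holds for a suitable $C_0$, and every set of $v\leq cn$ vertices spans fewer than $6v/5$ edges.
\end{lemma}

\begin{proof}
Let $v\leq n/2$ and $v+j\leq dv/2$. The probability that some $v$ vertices span at least $v+j$ edges is at most
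\[
\binom nv2^{dv}(dv)^{v+j}(dn/2)^{-(v+j)}\leq C^v(v/n)^j .
\]
For $v\leq\sqrt n$ and $j=\lfloor C_0v/\log n\rfloor+1$, this is at most $n^{-1/4}(Ce^{-C_0/4})^v$. The sum over $v$ tends to zero if $C_0$ is large. For $j=\lceil v/5\rceil$ the bound is at most $(C^5v/n)^{v/5}$, and the sum over $v\leq cn$ tends to zero if $c$ is small.
\end{proof}

\begin{lemma}\label{l:count}
Let $1\leq\ell\leq\sqrt n$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item A connected multigraph with $e\leq\ell$ edges and cycle rank $s$ has, in expectation, at most $Cn^{1-s}q^e$ embeddings in the configuration model.
\item Up to isomorphism, there are at most $(\ell+1)^{3s+1}$ reduced multigraphs with at most $\ell$ edges and cycle rank $s$. At most $(\ell+1)^{3s}$ of them have $v_0=v_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $v=e+1-s$ be the number of vertices. There are at most $n^v\prod_u dq^{\deg u-1}=n^vd^vq^{2e-v}$ ways to place the vertices and half-edges. The required pairs are present with probability at most $C(dn)^{-e}$. The product of the two bounds is $Cn^{1-s}q^e(d/q)^{1-s}$.

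For (ii), start from a path between the roots, which is trivial if they coincide. As long as edges remain, leave the current subgraph along a new edge, and continue until a vertex already seen is reached. This is possible because new vertices have degree at least $2$. Each such step raises the cycle rank by one. It is specified by its starting vertex, its length and its final vertex, in at most $(\ell+1)^3$ ways.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:good}]
Property (P1) follows from Friedman's theorem \cite{Fri}, which states that $\max(\lambda_2,|\lambda_n|)\leq\rho+o(1)$ with high probability. Property (P3) is part of Lemma \ref{l:sparse}.

For (P2), let $Z$ be the number of cycles of length $L$. Then
\[
\bE[Z]=\frac{n(n-1)\cdots(n-L+1)\,(dq)^L}{2L\prod_{i=0}^{L-1}(dn-2i-1)}=(1+o(1))\frac{q^L}{2L}.
\]
The same computation shows that the expected number of ordered pairs of vertex-disjoint cycles of length $L$ is $(1+o(1))(\bE[Z])^2$. Let $Z'$ be the number of ordered pairs of distinct such cycles that share a vertex. The union of such a pair has minimum degree at least $2$, at most $2L$ edges, and cycle rank $s\geq2$. It contains at most $2^s$ cycles. By Lemma \ref{l:count},
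\[
\bE[Z']\leq C\sum_{s\geq2}4^s(2L+1)^{3s}n^{1-s}q^{2L}\leq\frac{CL^6q^{2L}}n=o(q^L/L).
\]
Chebyshev's and Markov's inequalities now give $|\cC|\geq Z-Z'\geq q^L/(4L)$ with high probability.

For (P4), we count isomorphism types of diagrams. Let $s'$ be the cycle rank of $K/\cM$, so that $s=s'+p+p'$. There are at most $(R+1)^{3s'+1}$ choices for $K/\cM$. There are at most $(R+1)^p$ choices for the images of the thin cycles. The images of the other cycles of $\cM$ are nodes. By \eqref{e:chains} there are at most $2^{2s'+2}$ choices for them, and $p'\leq2s'+2$.

At most $2p+6s'+2$ half-edges are attached to the contracted cycles. Choosing their positions on the cycles, and those of the roots, gives at most $L^{2p+6s'+4}$ possibilities. These data determine the type of the diagram.

By Lemma \ref{l:count}(i) and \eqref{e:weight}, each type has expected total weight at most
\[
C(\log n)^{40(s+1)}\,n^{1-s'}\Big(\frac{q^{L/2}}n\Big)^p\Big(\frac{q^L}n\Big)^{p'}.
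\]
Since $q^L\leq n$, the expected weight of all diagrams is at most
\[
nR(\log n)^C\sum_{s',p\geq0}\Big(\frac{R^3(\log n)^C}n\Big)^{s'}\Big(\frac{R(\log n)^C}{\sqrt n}\Big)^p\leq n^2,
\]
where we used $R^3=n^{1-\fa}$. Markov's inequality gives (P4).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGV} M. Ab\'ert, Y. Glasner and B. Vir\'ag. The measurable Kesten theorem. \emph{Ann. Probab.} 44, 2016.
\bibitem{ACKM} N. Agarwal, K. Chandrasekaran, A. Kolla and V. Madan. On the expansion of group-based lifts. \emph{SIAM J. Discrete Math.} 33, 2019.
\bibitem{Ana} N. Anantharaman. Some relations between the spectra of simple and non-backtracking random walks. arXiv:1703.03852.
\bibitem{Aom} K. Aomoto. Point spectrum on a quasi homogeneous tree. \emph{Pacific J. Math.} 147, 1991.
\bibitem{Bei} J. Beiruty. Counterexamples to the Bilu--Linial signing conjecture in every degree $d\geq3$ and an improved upper bound. arXiv:2611.37383.
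\bibitem{BL} Y. Bilu and N. Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26, 2006.
\bibitem{Bol} B. Bollob\'as. The asymptotic number of unlabelled regular graphs. \emph{J. London Math. Soc.} 26, 1982.
\bibitem{Bol2} B. Bollob\'as. \emph{Random Graphs}. Second edition, Cambridge University Press, 2001.
\bibitem{BC} C. Bordenave and B. Collins. Eigenvalues of random lifts and polynomials of random permutation matrices. \emph{Ann. of Math.} 190, 2019.
\bibitem{CV} K. Chandrasekaran and A. Velingker. Towards constructing Ramanujan graphs using shift lifts. arXiv:1502.07410.
\bibitem{Fri} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.
\bibitem{Fru} R. Frucht. Graphs of degree three with a given abstract group. \emph{Canad. J. Math.} 1, 1949.
\bibitem{HPS} C. Hall, D. Puder and W. F. Sawin. Ramanujan coverings of graphs. \emph{Adv. Math.} 323, 2018.
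\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43, 2006.
\bibitem{HLY} J. Huang, B. Landon and H.-T. Yau. Transition from Tracy--Widom to Gaussian fluctuations of extremal eigenvalues of sparse Erd\H{o}s--R\'enyi graphs. \emph{Ann. Probab.} 48, 2020.
\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
\bibitem{HY} J. Huang and H.-T. Yau. Spectrum of random $d$-regular graphs up to the edge. \emph{Comm. Pure Appl. Math.} 77, 2024. arXiv:2102.00963.
\bibitem{IMMPTZ} M. Isaev, T. Makai, B. McKay, P. Pra\l at, J. Tan and M. Zhukovskii. Canonical labelling of random regular graphs. arXiv:2602.17567.
\bibitem{JMOPT} F. G. Jeronimo, T. Mittal, R. O'Donnell, P. Paredes and M. Tulsiani. Explicit abelian lifts and quantum LDPC codes. arXiv:2112.01647.
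\bibitem{LS} J. O. Lee and K. Schnelli. Local law and Tracy--Widom limit for sparse random matrices. \emph{Probab. Theory Related Fields} 171, 2018.
\bibitem{LPV} S. Liu, N. Peyerimhoff and A. Vdovina. Signatures, lifts, and eigenvalues of graphs. arXiv:1412.6841.
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. \emph{Combinatorica} 8, 1988.
\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava. Interlacing families I: Bipartite Ramanujan graphs of all degrees. \emph{Ann. of Math.} 182, 2015.
\bibitem{MN} M. Marcus and M. Newman. Inequalities for the permanent function. \emph{Ann. of Math.} 75, 1962.
\bibitem{Mar} G. A. Margulis. Explicit group-theoretic constructions of combinatorial schemes and their applications in the construction of expanders and concentrators. \emph{Problemy Peredachi Informatsii} 24, 1988.
\bibitem{MW} B. D. McKay and N. C. Wormald. Automorphisms of random graphs with specified vertices. \emph{Combinatorica} 4, 1984.
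\bibitem{MOP} S. Mohanty, R. O'Donnell and P. Paredes. Explicit near-Ramanujan graphs of every degree. In \emph{Proc. STOC}, 2020.
\bibitem{Mor} M. Morgenstern. Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$. \emph{J. Combin. Theory Ser. B} 62, 1994.
\bibitem{OAI} OpenAI. Deterministic nonbipartite Ramanujan graphs in every fixed degree. Preprint, 2026.
\bibitem{PK} P. Panteleev and G. Kalachev. Quantum LDPC codes with almost linear minimum distance. \emph{IEEE Trans. Inform. Theory} 68, 2022.
\bibitem{Sab} G. Sabidussi. Graphs with given group and given graph-theoretical properties. \emph{Canad. J. Math.} 9, 1957.
\bibitem{Sod} S. Sodin. The Tracy--Widom law for some sparse random matrices. \emph{J. Stat. Phys.} 136, 2009.
\bibitem{Xu} Z. Xu. A 3-regular counterexample to the Bilu--Linial signing conjecture. arXiv:2609.15591.
\end{thebibliography}

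\end{document}
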